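\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\ree}{\R^{n+1}}
\newcommand{\Lp}{\mathrm{L}}
\newcommand{\W}{\mathrm{W}}
\newcommand{\C}{\mathrm{C}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dhalf}{D_t^{1/2}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
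\newcommand{\bA}{\mathbf{A}}
\newcommand{\eps}{\varepsilon}

\title[Sharp exponents for parabolic systems]{Sharp exponents for weak solutions to linear parabolic systems with measurable coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 35K40, 35B65. Secondary: 35R05, 42B37.}
\keywords{Parabolic systems, H\"older continuity in time, G\aa rding inequality, Meyers exponent, monotonicity formula, Lipschitz truncation}

\begin{document}

\begin{abstract}
Consider a linear parabolic system whose measurable coefficients are bounded by $\Lambda$ and satisfy a G\aa rding inequality with constant $\lambda$. We show that weak solutions are locally H\"older continuous in time with values in $\Lp^p$ for all $2\le p<2\Lambda/(\Lambda-\lambda)$, with exponent $\lambda/(\lambda+\Lambda)$ when $p=2$. Their gradient and half-order time derivative are locally in $\Lp^p$ for all $p<1+\sqrt{(\Lambda+\lambda)/(\Lambda-\lambda)}$. None of these three functions of $\lambda$ and $\Lambda$ can be improved.
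\end{abstract}

\maketitle

\section{Introduction}

We study the local regularity of $\IC^m$-valued weak solutions to the system
\begin{equation}\label{eq:sys}
 \partial_t u-\dv A(t,x)\nabla u=0
\end{equation}
in a cylinder $\Omega\subseteq\R\times\R^n$, $n\ge1$. The coefficients are merely measurable. They are bounded by $\Lambda$ and satisfy a weak G\aa rding inequality with constant $\lambda<\Lambda$, see Section~\ref{sec:notation}. We ask how much regularity these two numbers guarantee.

Solutions to systems can be discontinuous and unbounded. They are continuous in time with values in $\Lp^2_\loc$ by Lions' theory. Giaquinta--Struwe \cite{GS} proved higher integrability of $\nabla u$, and Ne\v cas--\v Sver\'ak \cite{NS} gained spatial integrability of $u$ uniformly in time. Auscher, Bortz, Egert and Saari \cite[Thm.~1.1]{ABES} then discovered that $u$ is H\"older continuous in time with values in $\Lp^p_\loc$ for some $p>2$. Their H\"older exponent is $1/2-1/p$, and it comes from an $\Lp^p$ bound for the gradient and the half-order time derivative \cite[Thm.~6.1]{ABES}. The number $p$ is produced by a lemma of Gehring type or by \v Sne\u\i berg's theorem. It depends on ellipticity, $n$ and $m$, and is not identified. Mooney \cite{Mooney} showed that for $n\ge 2$ it must tend to $2$ as $\lambda/\Lambda\to0$. Interpolation also yields H\"older exponents for abstract variational problems \cite{DER,BV}, and explicit dimension-free $\Lp^p$ ranges for time-independent, pointwise elliptic systems \cite{BE}. To our knowledge, the optimal exponents for \eqref{eq:sys} have remained unknown. Under the hypotheses of \cite{ABES} we prove the following.

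\begin{thm}\label{thm:main}
Let
\[
 p_0:=\frac{2\Lambda}{\Lambda-\lambda},\qquad
 \alpha(p):=\frac{2\Lambda}{\Lambda+\lambda}\Big(\frac1p-\frac1{p_0}\Big).
\]
As a function of time, every weak solution to \eqref{eq:sys} is locally bounded with values in $\Lp^{p_0}_\loc$. For $2\le p<p_0$ it is locally H\"older continuous of order $\alpha(p)$ with values in $\Lp^p_\loc$. In particular, the order in $\Lp^2_\loc$ is $\alpha(2)=\lambda/(\lambda+\Lambda)$.
\end{thm}

We also find the exact range for the higher integrability behind the result of \cite{ABES}. Here $\dhalf$ and $H_t$ are the Fourier multipliers in time with symbols $|\tau|^{1/2}$ and $\ii\operatorname{sgn}\tau$.

\begin{thm}\label{thm:grad}
Let $u$ be a weak solution to \eqref{eq:sys}, let $\chi\in\C_0^\infty(\Omega)$ and let
\[
 2<p<q_0:=1+\sqrt{\frac{\Lambda+\lambda}{\Lambda-\lambda}}.
\]
Then $|\nabla(\chi u)|+|\dhalf(\chi u)|+|H_t\dhalf(\chi u)|\in\Lp^p(\ree)$, and $\chi u$ is H\"older continuous of order $1/2-1/p$ in time with values in $\Lp^p(\R^n)$.
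\end{thm}

The number $q_0$ is the exponent $2K/(K-1)$, with $K+1/K=2\Lambda/\lambda$, that Astala's theorem gives for real elliptic equations in the plane \cite{Astala,LN}. The recent proof of Iwaniec's conjecture by Agazzi et al.\ \cite{Iw} announces consequences for elliptic equations in all dimensions. Theorem~\ref{thm:grad} builds on an idea from that proof. What is new here is the parabolic setting and, above all, that no pointwise ellipticity is assumed.

\subsection{Strategy of the proofs}

As in \cite{ABES}, we multiply by a cut-off function and work on $\ree$. We then differentiate three convex functionals along the solution.

The first is Peetre's $K$-functional between $\Lp^2$ and $\dot\W^{1,2}$, at a scale proportional to the time $s$ that remains until a fixed moment. For the right constant of proportionality, its quotient by $s^{2\alpha(2)}$ is monotone up to harmless errors. This is the content of Section~\ref{sec:L2}. Weighted $\Lp^2$ estimates have a long history in the theory of systems close to the heat equation, see Koshelev \cite{Koshelev} and Kalita \cite{Kalita}, but we have not seen this formula before.

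The second is the $\Lp^p$ norm. For pointwise elliptic coefficients, its dissipativity in the range $|1-2/p|\le\lambda/\Lambda$ belongs to the theory of $p$-ellipticity \cite{CM,CD,DLP}. In Section~\ref{sec:local} a trace norm computation shows that G\aa rding's inequality gives the same range.

The third is the squared $\Lp^2$ distance to a ball of Lipschitz functions. The projection onto such a ball is the key tool in \cite{Iw}. Since it comes from a convex functional, it is compatible with the time derivative. In Section~\ref{sec:grad} we integrate over the radius of the ball, as Baernstein and Montgomery-Smith \cite{BM} did to produce Burkholder's function. The main difficulty is that G\aa rding's inequality can only be applied to gradients. Lemma~\ref{lem:key} provides gradients for which nothing is lost.

\subsection{Main results}

A quantitative form of Theorem~\ref{thm:main}, which includes spatial regularity, is Theorem~\ref{thm:local}. An inhomogeneous gradient estimate with a dimension-free constant is Proposition~\ref{prop:apriori}. The three exponents $\alpha(2)$, $p_0$ and $q_0$ are optimal in the following sense, as we show in Section~\ref{sec:examples}.

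\begin{thm}\label{thm:sharp}
Let $0<\lambda<\Lambda$. In each of the following situations there are real coefficients with $|A|\le\Lambda$ and $A\zeta\cdot\zeta\ge\lambda|\zeta|^2$ pointwise, and a weak solution $u$ to \eqref{eq:sys} on $\ree$ with the stated property.
\begin{enumerate}
\item For every $n\ge1$, every $\alpha>\lambda/(\lambda+\Lambda)$ and a suitable $m$: $u$ is not locally H\"older continuous of order $\alpha$ in time, even with values in $\Lp^1_\loc$.
\item For every $p>p_0$, every large $n$ and a suitable $m$: $u(t,\cdot)\notin\Lp^p_\loc$ for all $t$.
\item For all $n,m\ge2$: $\nabla u\notin\Lp^{q_0}_\loc$.
\end{enumerate}
\end{thm}

Two questions are not settled here. First, we do not determine the best H\"older exponent for $2<p<p_0$. Among exponents valid for all $n$ and $m$, it lies between $\alpha(p)$ and $\alpha(2)$. Theorem~\ref{thm:grad} improves on $\alpha(p)$ for $p$ near $q_0$ if $\lambda/\Lambda>3/5$. Second, $p_0$ is the best exponent valid in all dimensions, but in a fixed dimension one may do better, see Remark~\ref{rem:dim}.

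\section{Notation and basic definitions}\label{sec:notation}

\subsection{Ellipticity}

All finite-dimensional spaces carry the Euclidean norm, and $|A|$ is the operator norm. We assume that $A\in\Lp^\infty(\ree;\mathcal L(\IC^{mn}))$ satisfies $|A|\le\Lambda$ and that, for some $0<\lambda<\Lambda$, some $\kappa\ge0$ and almost every $t$,
\[
 \operatorname{Re}\int_{\R^n}A(t,x)\nabla w\cdot\overline{\nabla w}\dd x\ge\lambda\|\nabla w\|_2^2-\kappa\|w\|_2^2,
 \qquad w\in\W^{1,2}(\R^n;\IC^m).
\]
A complex system is a real system of twice the size with the same constants. We therefore work with $\R^m$-valued functions and real inner products. Put $\theta:=\lambda/\Lambda\in(0,1)$. A change of the time scale makes $\Lambda=1$, and a parabolic dilation makes $\kappa$ as small as we wish. So we assume from now on that
\begin{equation}\label{eq:garding}
 |A|\le1,\qquad \int_{\R^n}A\nabla w\cdot\nabla w\ge\theta\|\nabla w\|_2^2-(1-\theta)\|w\|_2^2 .
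\end{equation}
Note that $1-2/p_0=\theta$ and $p_0-1=(q_0-1)^2$. In particular, $2<q_0<p_0$.

\subsection{Weak solutions}

Let $\Omega=I_0\times Q_0$ be the product of an open interval and an open ball. A weak solution is a function $u\in\Lp^2_\loc(I_0;\W^{1,2}_\loc(Q_0))$ that satisfies \eqref{eq:sys} in the sense of distributions. Let $\cV$ be the space of all $v\in\Lp^2(\R;\W^{1,2}(\R^n))$ with $\partial_tv\in\Lp^2(\R;\W^{-1,2}(\R^n))$. By Lions' lemma, $\cV\subset\C_0(\R;\Lp^2(\R^n))$.

If $\chi\in\C_0^\infty(\Omega)$ is real-valued, then $v:=\chi u$ belongs to $\cV$ and solves
\begin{equation}\label{eq:loc}
 \partial_tv=\dv(A\nabla v+F)+f\quad\text{on }\ree,
\end{equation}
with $f=u\,\partial_t\chi-(A\nabla u)\nabla\chi$ and $F=-A(u\otimes\nabla\chi)$. Thus
\begin{equation}\label{eq:data}
 |f|\le C(|u|+|\nabla u|)\mathbf 1_{\supp\chi},\qquad |F|\le C|u|\mathbf 1_{\supp\chi}.
\end{equation}
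We use the classical energy estimate, see \cite[Prop.~3.1 and 4.3]{ABES}: for compact $K\subset\Omega$,
\begin{equation}\label{eq:energy}
 \|\nabla u\|_{\Lp^2(K)}+\sup_t\|(\mathbf 1_Ku)(t)\|_2\le C\|u\|_{\Lp^2(\Omega)}.
\end{equation}

\subsection{A chain rule}

\begin{lem}\label{lem:chain}
Let $\cE$ be a $\C^1$ functional on $\Lp^2(\R^n)$ whose gradient $h$ is Lipschitz on $\Lp^2$ and satisfies $\|h(w)\|_{\W^{1,2}}\le C\|w\|_{\W^{1,2}}$. Then for $v\in\cV$ and $t_1<t_2$,
\[
 \cE(v(t_2))-\cE(v(t_1))=\int_{t_1}^{t_2}\langle\partial_tv,h(v)\rangle\dd t .
\]
\end{lem}

\begin{proof}
The identity holds for mollifications $v_\eps$ of $v$ in time. We have $v_\eps\to v$ in $\cV$. The functions $h(v_\eps)$ converge to $h(v)$ in $\Lp^2(\ree)$ and are bounded in $\Lp^2(\R;\W^{1,2})$, so they converge weakly in the latter space. This allows us to pass to the limit.
\end{proof}

\section{The global estimate in \texorpdfstring{$\Lp^2$}{L2}: a monotonicity formula}\label{sec:L2}

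In this section $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $\Lp^2(\R^n)$, and constants depend only on $\theta$. We put
\[
 c:=1+\frac1\theta,\qquad \beta:=\frac2c=\frac{2\theta}{1+\theta}=2\alpha(2)<1 .
\]

\begin{prop}\label{prop:L2}
Let $v\in\cV$ solve \eqref{eq:loc} with $f,F\in\Lp^2(\ree)$. Suppose that $\|f\|_{\Lp^2(\ree)}\le1$ and that $\|v(t)\|,\|F(t)\|\le1$ for almost every $t$. Then for all $t,t'\in\R$ and $y\in\R^n$,
\[
 \|v(t,\cdot+y)-v(t',\cdot)\|^2\le C\big(|t-t'|+|y|^2\big)^\beta .
\]
\end{prop}

\begin{proof}
For $\rho>0$ let $R_\rho:=(1-\rho\Delta)^{-1}$. With the unitary Fourier transform, define
\[
 K(\rho,w):=\|w-R_\rho w\|^2+\rho\|\nabla R_\rho w\|^2=\int_{\R^n}\frac{\rho|\xi|^2}{1+\rho|\xi|^2}\,|\widehat w(\xi)|^2\dd\xi .
\]

\emph{Step 1: Two differential inequalities.} Fix $t_0\in\R$. For $0<s\le1$ we evaluate all functions at time $t_0-s$ and put
\[
 \Phi(s):=K(cs,v),\qquad E:=\nabla v,\qquad\sigma:=AE,\qquad G:=R_{cs}E .
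\]
On the Fourier side we see that $\Phi=cs\langle G,E\rangle$, that $\|E-G\|\le\|E\|$, and that $\Phi$ is locally absolutely continuous with $\Phi'=c\|G\|^2-2\langle\partial_tv,v-R_{cs}v\rangle$. By the equation,
\[
 \Phi'\ge M-2\|E\|-2\|f\|\Phi^{1/2},\qquad M:=c\|G\|^2+2\langle\sigma,E-G\rangle .
\]
From \eqref{eq:garding} we know that $\|\sigma\|\le\|E\|$ and $\langle\sigma,E\rangle\ge\theta\|E\|^2-1$. Hence
\[
 \|E+\sigma\|^2\le2\|E\|^2+2\langle\sigma,E\rangle\le2c\langle\sigma,E\rangle+\frac2\theta .
\]
Since $\beta\Phi/s=2\langle G,E\rangle$, completing the square gives the key inequality
\begin{equation}\label{eq:M1}
 M-\frac\beta s\Phi=c\Big\|G-\frac{E+\sigma}c\Big\|^2+2\langle\sigma,E\rangle-\frac1c\|E+\sigma\|^2\ge-2 .
\end{equation}
As $2\langle\sigma,G\rangle\le\theta\|E\|^2+c\|G\|^2$, we also have
\begin{equation}\label{eq:M2}
 M\ge\theta\|E\|^2-2 .
\end{equation}

\emph{Step 2: Decay.} Let $\delta:=(1-\beta)/2$. We average \eqref{eq:M1} and \eqref{eq:M2} with weights $1-s^\delta$ and $s^\delta$, and use
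\[
 2\|E\|\le\theta s^\delta\|E\|^2+\theta^{-1}s^{-\delta},\qquad
 2\|f\|\Phi^{1/2}\le s^{\delta-1}\Phi+s^{1-\delta}\|f\|^2 .
\]
The result is
\[
 \Phi'\ge\Big(\frac\beta s-2s^{\delta-1}\Big)\Phi-2-\theta^{-1}s^{-\delta}-s^{1-\delta}\|f\|^2 .
\]
Because $\beta+\delta<1$, the derivative of $s^{-\beta}e^{2s^\delta/\delta}\Phi(s)$ is bounded from below by a function whose $\Lp^1(0,1)$ norm is at most $C$. Since $\Phi(1)\le1$, we conclude that $\Phi(s)\le Cs^\beta$. Next, \eqref{eq:M2} gives $\frac\theta2\|E\|^2\le\Phi'+C+2\|f\|\Phi^{1/2}$, which we integrate. As $t_0$ was arbitrary, we obtain
\begin{equation}\label{eq:decay}
 K(r,v(t))+\int_{t-r}^t\|\nabla v\|^2\le Cr^\beta,\qquad t\in\R,\ 0<r\le1 .
\end{equation}

\emph{Step 3: Conclusion.} We may assume that $|y|\le1$ and $0<r:=t-t'\le1$. Plancherel's theorem gives $\|v(t,\cdot+y)-v(t,\cdot)\|^2\le5K(|y|^2,v(t))$. At both times $t$ and $t'$ we have $\|v-R_rv\|^2\le K(r,v)$. Finally, $R_r\dv$ has norm at most $r^{-1/2}$ on $\Lp^2$, so that
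\[
 \|R_r(v(t)-v(t'))\|\le\int_{t'}^t\big(r^{-1/2}(\|\nabla v\|+\|F\|)+\|f\|\big)\le Cr^{\beta/2}
\]
by \eqref{eq:decay} and the Cauchy--Schwarz inequality. These three bounds and \eqref{eq:decay} yield the claim.
\end{proof}

\section{Local estimates}\label{sec:local}

The following theorem contains Theorem~\ref{thm:main}, since $u\in\Lp^2(\Omega)$ after shrinking $\Omega$.

\begin{thm}\label{thm:local}
Let $u\in\Lp^2(\Omega)$ be a weak solution to \eqref{eq:sys}, let $\chi\in\C_0^\infty(\Omega)$ be real-valued and let $v:=\chi u$. For $2\le p\le p_0$, all $t,t'\in\R$ and all $y\in\R^n$,
\[
 \|v(t)\|_{p_0}\le C\|u\|_{\Lp^2(\Omega)},\qquad
 \|v(t,\cdot+y)-v(t',\cdot)\|_p\le C\big(|t-t'|+|y|^2\big)^{\alpha(p)}\|u\|_{\Lp^2(\Omega)} .
\]
The constant depends only on ellipticity, $n$, $m$, $\Omega$ and $\chi$.
\end{thm}

We need an algebraic lemma. It compares the form that appears upon testing with $|v|^{p-2}v$ to the form of a single gradient. No positivity of $A$ is assumed.

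\begin{lem}\label{lem:alg}
Let $A$ be a linear map on a Euclidean space with $|A|\le1$. Let $a\perp b$, $G:=a+b$ and $0\le\mu\le\nu\le1$. Then
\[
 \Big(1-\frac{\nu^2}2\Big)A(G-\mu a)\cdot(G+\mu a)\ge AG\cdot G-\nu|G|^2 .
\]
\end{lem}

\begin{proof}
We may assume that $|G|=1$, $a=\sqrt s\,e_1$ and $b=\sqrt{1-s}\,e_2$, with $e_1,e_2$ orthonormal and $0\le s\le1$. Put $\gamma:=1-\nu^2/2$ and consider the $2\times2$ matrix
\[
 N:=G\otimes G-\gamma\,(G-\mu a)\otimes(G+\mu a).
\]
We have to show that $\sum N_{ij}\,Ae_i\cdot e_j\le\nu$. The left-hand side is at most the sum $\|N\|_1$ of the singular values of $N$. Since $\det N=\gamma\mu^2s(1-s)\ge0$, we have
\begin{align*}
 \|N\|_1^2&=(N_{11}+N_{22})^2+(N_{12}-N_{21})^2
 =\Big(\frac{\nu^2}2+\gamma\mu^2s\Big)^2+4\gamma^2\mu^2s(1-s)\\
 &\le\nu^2\Big(2(1-\gamma)\Big(\frac12+\gamma s\Big)^2+4\gamma^2s(1-s)\Big)
 =\nu^2\Big(1-2(1+\gamma)\Big(\gamma s-\frac12\Big)^2\Big)\le\nu^2.\qedhere
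\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We normalize $\|u\|_{\Lp^2(\Omega)}=1$.

\emph{Step 1: The $\Lp^p$ energy inequality.} Let $2\le p\le p_0$, so that $\nu:=1-2/p\le\theta$. For $N>1$ put $\varphi(r):=\min(1+r,N)^{(p-2)/2}$. We abbreviate $\varphi=\varphi(|v|)$ and $\eta:=|v|\varphi'(|v|)/\varphi(|v|)\in[0,(p-2)/2]$. Write $\nabla v=a_0+b_0$, where $a_0:=\frac v{|v|}\otimes\nabla|v|$, with $a_0:=0$ where $v=0$. Then $a_0\perp b_0$ and
\[
 G:=\nabla(\varphi v)=a+b,\qquad a:=\varphi(1+\eta)a_0,\qquad b:=\varphi b_0 .
\]
With $\mu:=\eta/(1+\eta)\le\nu$ we have $\varphi\nabla v=G-\mu a$ and $\nabla(\varphi^2v)=\varphi(G+\mu a)$. We apply Lemma~\ref{lem:alg} pointwise and then \eqref{eq:garding} to $\varphi v$. As $|G|\ge\varphi|\nabla v|$, this gives
\[
 \int_{\R^n}A\nabla v\cdot\nabla(\varphi^2v)\ge(\theta-\nu)\int_{\R^n}\varphi^2|\nabla v|^2-2\int_{\R^n}\varphi^2|v|^2 .
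\]
Now we use Lemma~\ref{lem:chain} for $\cE(v):=\int_{\R^n}\int_0^{|v|}\varphi(r)^2r\dd r\dd x$, whose gradient is $\varphi^2v$. We estimate the terms with $f$ and $F$ by \eqref{eq:data} and let $N\to\infty$. This yields
\begin{equation}\label{eq:Lp}
 \sup_t\|v(t)\|_p^p+(\theta-\nu)\iint(1+|v|)^{p-2}|\nabla v|^2\le C\iint_{\supp\chi}(1+|u|)^{p-1}(|u|+|\nabla u|).
\end{equation}

\emph{Step 2: Iteration.} Call $q\ge2$ \emph{good} if $u\in\Lp^\infty_\loc(I_0;\Lp^q_\loc(Q_0))$ and $(1+|u|)^{q-2}|\nabla u|^2\in\Lp^1_\loc(\Omega)$, with bounds that depend only on the data and the compact set. By \eqref{eq:energy}, the exponent $2$ is good.

Let $q$ be good. The embedding $\Lp^\infty(\Lp^2)\cap\Lp^2(\W^{1,2})\subset\Lp^{2+4/n}$, applied locally to $(1+|u|)^{q/2}$, gives $u\in\Lp^{q(1+2/n)}_\loc(\Omega)$. If $q\le p\le\min(q(1+1/n),p_0)$, then $2p-q\le q(1+2/n)$. So the right-hand side of \eqref{eq:Lp} is bounded, by the Cauchy--Schwarz inequality. If $p<p_0$, then $\theta>\nu$ and $p$ is good. If $p=p_0$, we still obtain the bound for $\sup_t\|v(t)\|_{p_0}$. We reach $p_0$ after finitely many steps.

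\emph{Step 3: Interpolation.} By \eqref{eq:data} and \eqref{eq:energy}, Proposition~\ref{prop:L2} applies to a fixed multiple of $v$. This proves the second estimate for $p=2$. For $p=p_0$ it follows from the first one, since $\alpha(p_0)=0$. As $\alpha(p)$ is affine in $1/p$, H\"older's inequality gives the remaining cases.
\end{proof}

\begin{rem}\label{rem:dim}
The case $p=2$ shows that $v(t)$ is bounded in the Besov space $\mathrm B^\beta_{2,\infty}(\R^n)$, hence in $\Lp^p$ for $0\le1/2-1/p<\beta/n$. For $n=2$ this is the range $2\le p<2(\Lambda+\lambda)/(\Lambda-\lambda)$, which extends beyond $p_0$.
\end{rem}

\section{Higher integrability of the parabolic differential}\label{sec:grad}

Throughout this section $2<p<q_0$. It is convenient to include the function in its gradient. Put
\[
 Dw:=(w,\nabla w),\qquad D^*(g_0,g):=g_0-\dv g,\qquad \bA:=\begin{pmatrix}I&0\\0&A\end{pmatrix}.
\]
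Then \eqref{eq:garding} becomes
\begin{equation}\label{eq:garding2}
 |\bA|\le1,\qquad\int_{\R^n}\bA Dw\cdot Dw\ge\theta\|Dw\|_2^2,\qquad w\in\W^{1,2}(\R^n).
\end{equation}
Theorem~\ref{thm:grad} will follow from an a priori estimate.

\begin{prop}\label{prop:apriori}
Let $\bA$ be any measurable matrix function that satisfies \eqref{eq:garding2} for almost every $t$. If $v\in\cV$ solves $\partial_tv+D^*(\bA Dv+F)=0$ and $Dv,F\in(\Lp^2\cap\Lp^p)(\ree)$, then
\[
 \|Dv\|_p\le C\|F\|_p,
\]
where $C$ depends only on $p$ and $\theta$.
\end{prop}

\subsection{Truncation}

For scalar functions and with a constraint in place of a penalty, the next lemma is in \cite[Sec.~2]{Iw}. The proof given there uses the maximum of two functions. For vector-valued functions we use instead that derivatives vanish on zero sets, as is done for the Br\'ezis--Strauss decomposition in \cite{BHV}.

\begin{lem}\label{lem:trunc}
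Let $\ell,N>0$. There is a functional $\cE$ as in Lemma~\ref{lem:chain}, with $0\le\cE(v)\le\frac12\|v\|_2^2$, such that for $v\in\W^{1,2}(\R^n)$ its gradient $h=h(v)$ and $w:=v-h$ satisfy:
\begin{enumerate}
\item $\int Dw\cdot Dh\ge0$, and hence $\|Dw\|_2,\|Dh\|_2\le\|Dv\|_2$;
\item $Dw=Dv$ almost everywhere on $\{|Dw|\le\ell\}$;
\item $\|(|Dw|-\ell)_+\|_2\le N^{-1/2}\|v\|_2$.
\end{enumerate}
Moreover, $h\in\Lp^2$ depends continuously on $(\ell,N)$.
\end{lem}

\begin{proof}
For $w\in\Lp^2(\R^n)$ put $J(w):=\frac N2\int(|Dw|-\ell)_+^2$ if $w\in\W^{1,2}_\loc$, and $J(w):=\infty$ otherwise. This functional is convex and lower semicontinuous on $\Lp^2$. Let
\[
 \cE(v):=\min_w\Big(\frac12\|v-w\|_2^2+J(w)\Big).
\]
By Moreau's theorem \cite{Moreau}, the minimizer $w$ is unique, $\cE$ is $\C^1$ with gradient $h=v-w$, and $\langle w-w',h-h'\rangle\ge0$ for the pairs associated with any two functions $v$ and $v'$. In particular, $w$ and $h$ are $1$-Lipschitz functions of $v$. The competitor $0$ gives the bound for $\cE$ and (iii).

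Taking $v'=0$ gives $\langle w,h\rangle\ge0$. Taking for $v'$ a translate of $v$ and passing to the limit in difference quotients gives $w,h\in\W^{1,2}$ and $\langle\nabla w,\nabla h\rangle\ge0$. This is (i).

Let $\pi_\ell$ be the nearest point projection onto the closed ball of radius $\ell$. The Euler--Lagrange equation is $h=D^*V$, where $V:=\Psi(Dw)$ and $\Psi(\zeta):=N(\zeta-\pi_\ell\zeta)$. The map $\Psi$ satisfies $|\Psi(\zeta)-\Psi(\zeta')|^2\le N(\Psi(\zeta)-\Psi(\zeta'))\cdot(\zeta-\zeta')$. For the differences $\delta_yg:=g(\cdot+y)-g$ we obtain
\[
 \|\delta_yV\|_2^2\le N\langle\delta_yV,D\delta_yw\rangle=N\langle\delta_yh,\delta_yw\rangle\le N|y|^2\|Dv\|_2^2 .
\]
Thus $V\in\W^{1,2}$. The gradient of a Sobolev function vanishes almost everywhere on its zero set. Hence $h=D^*V=0$, and then $Dh=0$, almost everywhere on $\{V=0\}=\{|Dw|\le\ell\}$. This is (ii).

Finally, let $\widetilde\Psi$ and $\widetilde w$ belong to other parameters and the same $v$. The two Euler--Lagrange equations and the monotonicity of $\widetilde\Psi$ give $\|w-\widetilde w\|_2^2\le2\|(\widetilde\Psi-\Psi)(Dw)\|_2\|Dv\|_2$. Continuity follows by dominated convergence.
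\end{proof}

\subsection{The key inequality}

Let $E$ be a vector in a Euclidean space. A \emph{truncation of $E$} is a measurable family of vectors $(W_\ell)_{\ell>0}$ such that, for almost every $\ell$,
\[
 \text{either}\quad|W_\ell|=\ell,\qquad\text{or}\quad W_\ell=E\ \text{ and }\ |E|\le\ell,
\]
and such that $r^p:=p\int_B\ell^{p-1}\dd\ell$ is finite for $B:=\{\ell:W_\ell\ne E\}$. We write $z_\ell:=E-W_\ell$. We have $r\ge|E|$ and $|z_\ell|\le|E|+\ell$. Also $\int_B\ell^{a-1}\dd\ell\le r^a/a$ for $0<a\le p$, because among sets with given $r$ the interval $(0,r)$ maximizes this integral. Therefore
\begin{equation}\label{eq:r}
\begin{gathered}
 \int_0^\infty\ell^{p/2-2}|z_\ell|\dd\ell\le Cr^{p/2},\qquad
 \int_0^\infty\ell^{p-3}|z_\ell|\dd\ell\le Cr^{p-1},\\
 \int_0^\infty\ell^{p-3}|z_\ell|(\ell+|z_\ell|)\dd\ell\le Cr^p .
\end{gathered}
\end{equation}
Define
\[
 S:=(p-1)^2+1,\qquad\vartheta:=\frac{p(p-2)}S=1-\frac2S,\qquad\gamma:=\frac1{1-\vartheta^2}.
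\]
The assumption $p<q_0$ means exactly that $\vartheta<\theta$. Given a linear map $A$, let $\cG(\zeta):=A\zeta\cdot\zeta-\theta|\zeta|^2$ and
\[
 \cQ:=\begin{cases}
 \displaystyle\frac{\gamma(p-2)}4\,\cG\Big(\int_0^\infty\ell^{p/2-2}z_\ell\dd\ell\Big)&\text{if }p\le9/2,\\[3mm]
 \displaystyle\gamma\int_0^\infty\ell^{p-3}\cG(z_\ell)\dd\ell&\text{if }p>9/2 .
 \end{cases}
\]

\begin{lem}\label{lem:key}
There is $c_0=c_0(p,\theta)>0$ such that for every linear map $A$ with $|A|\le1$, every $E$ and every truncation of $E$,
\[
 \cJ:=\int_0^\infty\ell^{p-3}(W_\ell-AE)\cdot z_\ell\dd\ell+\cQ\le-c_0|E|^p .
\]
\end{lem}

We postpone the proof to the end of the section and first draw the consequences.

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
Let $E:=Dv$ and $0<\delta\le1$. We write $O(\delta)$ for terms bounded by $\delta$ times a constant independent of $\delta$ and $\ell$. For each $\ell>0$ we apply Lemma~\ref{lem:trunc} to $v(t)$ with $N=\delta^{-2}e^{2\ell}$. This gives $h_\ell\in\Lp^2(\R;\W^{1,2})$, which we can take jointly measurable in $(\ell,t,x)$. By Lemma~\ref{lem:chain} on the whole time axis and by Lemma~\ref{lem:trunc}(i),
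\[
 \iint(\bA E+F)\cdot Dh_\ell=0,\qquad\iint(E-Dh_\ell)\cdot Dh_\ell\ge0 .
\]
Put $W_\ell:=\pi_\ell(E-Dh_\ell)$ and $z_\ell:=E-W_\ell$. By (ii), the alternative in the definition of a truncation holds almost everywhere. By (iii),
\begin{equation}\label{eq:close}
 \|z_\ell-Dh_\ell\|_{\Lp^2(\ree)}\le\delta e^{-\ell}\|v\|_{\Lp^2(\ree)} .
\end{equation}
Since $\|Dh_\ell\|_2\le\|E\|_2$, it follows that
\begin{equation}\label{eq:two}
 \iint(\bA E+F)\cdot z_\ell=e^{-\ell}O(\delta),\qquad\iint W_\ell\cdot z_\ell\ge e^{-\ell}O(\delta).
\end{equation}

Where $z_\ell\ne0$ we have $W_\ell\cdot z_\ell\le\ell|E|-\ell^2\le2|E|^2\mathbf 1_{\{|E|>\ell/2\}}-\ell^2/2$. We insert this into the second relation in \eqref{eq:two} and integrate against $\ell^{p-3}\dd\ell$. For the function $r=r(t,x)$ defined above, this gives
\begin{equation}\label{eq:rp}
 \|r\|_p^p\le C\|E\|_p^p+O(\delta).
\end{equation}
So $(W_\ell)$ is a truncation of $E$ at almost every point, and by \eqref{eq:r} all integrals below converge absolutely.

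Next, $\iint\cQ\ge O(\delta)$, where $\cG$ is formed with $\bA(t,x)$. If $p>9/2$, this follows from \eqref{eq:garding2} applied to $h_\ell$, and \eqref{eq:close}. If $p\le9/2$, we apply \eqref{eq:garding2} to $\int_0^L\ell^{p/2-2}h_\ell\dd\ell$, use \eqref{eq:close}, and let $L\to\infty$. Dominated convergence applies by \eqref{eq:r} and \eqref{eq:rp}.

We now integrate \eqref{eq:two} against $\ell^{p-3}\dd\ell$ and use Lemma~\ref{lem:key} pointwise:
\[
 c_0\|E\|_p^p\le-\iint\cJ\le-\iint F\cdot\int_0^\infty\ell^{p-3}z_\ell\dd\ell+O(\delta)\le C\|F\|_p\|r\|_p^{p-1}+O(\delta).
\]
The claim follows from \eqref{eq:rp} on letting $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:grad}]
Let $\cH:=\partial_t+D^*D=\partial_t-\Delta+1$. By the Marcinkiewicz multiplier theorem, the operators $T:=D\cH^{-1}D^*$, $\dhalf\cH^{-1}D^*$ and $H_t\dhalf\cH^{-1}D^*$ are bounded on $\Lp^q(\ree)$ for $1<q<\infty$.

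For $0\le s\le1$ the matrices $\bA_s:=(1-s)I+s\bA$ satisfy \eqref{eq:garding2}. Put $L_s:=I-T(I-\bA_s)$. Let $E\in\Lp^2$ and $G:=L_sE$. Then $w:=\cH^{-1}D^*(I-\bA_s)E$ belongs to $\cV$ and satisfies
\[
 Dw=E-G,\qquad\partial_tw+D^*\big(\bA_sDw+(\bA_s-I)G\big)=0 .
\]
Testing with $w$ gives $\|E\|_2\le C\|G\|_2$. If also $E\in\Lp^p$, Proposition~\ref{prop:apriori} gives $\|E\|_p\le C\|G\|_p$. Both bounds are uniform in $s$, and $L_0=I$. By the method of continuity, $L_1$ is invertible on $\Lp^2\cap\Lp^p$. Since it is also injective on $\Lp^2$, we have
\begin{equation}\label{eq:reg}
 E\in\Lp^2,\quad L_1E\in\Lp^p\quad\Longrightarrow\quad E\in\Lp^p .
\end{equation}

Now let $\chi$ be real-valued and $v=\chi u$. We rewrite \eqref{eq:loc} as
\begin{equation}\label{eq:Hv}
 \cH v=D^*(I-\bA)Dv+f+v+\dv F,
\end{equation}
so that $L_1Dv=D\cH^{-1}(f+v+\dv F)$. By Theorem~\ref{thm:local}, $u\in\Lp^{p_0}_\loc(\Omega)$, and hence $F\in\Lp^p$. Suppose that $\nabla u\in\Lp^a_\loc(\Omega)$, where $2\le a\le p$ and $1/a-1/p<1/(n+2)$. Then $f+v\in\Lp^a$. The convolution kernel of $D\cH^{-1}$ lies in $\Lp^b(\ree)$ for $1\le b<(n+2)/(n+1)$, so Young's inequality gives $L_1Dv\in\Lp^p$. By \eqref{eq:reg}, $\nabla u\in\Lp^p_\loc(\Omega)$. Starting from $a=2$, we reach any $p<q_0$ in finitely many steps.

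The right-hand side of \eqref{eq:Hv} is now $D^*$ applied to an $\Lp^p$ function. Hence $\dhalf v$ and $H_t\dhalf v$ are in $\Lp^p$. H\"older continuity follows as in \cite[Sec.~8]{ABES}: we apply the embedding $\mathrm H^{1/2,p}(\R)\subset\C^{1/2-1/p}(\R)$ for almost every $x$ and integrate the $p$-th power.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:key}}

By continuity in $A$ we may assume that $|A|<1$ in the first step. With $Y:=E-AE$ we have $(W_\ell-AE)\cdot z_\ell=Y\cdot z_\ell-|z_\ell|^2$.

\medskip\noindent\textbf{Step 1: Reduction to an interval.} We claim that, without decreasing $\cJ$, we can pass to a truncation for which there is $r\ge|E|$ such that
\begin{equation}\label{eq:interval}
 |W_\ell|=\ell\ \text{ for }\ell<r,\qquad W_\ell=E\ \text{ for }\ell>r .
\end{equation}

Let $p>9/2$. Then $\cJ=\int_0^\infty\ell^{p-3}\Gamma(z_\ell)\dd\ell$ with $\Gamma(z):=Y\cdot z-|z|^2+\gamma\cG(z)$. This quadratic polynomial is strictly concave since $\gamma(1-\theta)<1$. So $\{\Gamma\ge0\}$ is a compact convex set containing $0$. Let $r$ be the maximum of $|E-z|$ on this set, attained at $z^*$. For $\ell>r$ we replace $z_\ell$ by $0$. For $\ell<r$ with $|W_\ell|\neq\ell$ we have $z_\ell=0$ and $|E|<\ell$, and we replace $z_\ell$ by the point $z$ of the segment $[0,z^*]$ with $|E-z|=\ell$. Neither change decreases $\Gamma(z_\ell)$.

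Let $p\le9/2$. We keep $\phi:=\int_0^\infty\ell^{p/2-2}z_\ell\dd\ell$, and hence $\cQ$, fixed by means of a Lagrange multiplier. For a vector $g$ put $Y_\ell:=\frac12(Y+\ell^{1-p/2}g)$ and
\[
 H(g):=\int_0^\infty\ell^{p-3}\max\big(2Y_\ell\cdot z-|z|^2\big)\dd\ell .
\]
The maximum is taken over all $z=E-W$ with $|W|=\ell$, together with $z=0$ if $|E|\le\ell$. We have $2Y_\ell\cdot z-|z|^2=|Y_\ell|^2-|W-(E-Y_\ell)|^2$. Let $R(\ell):=|Y_\ell|+|E-Y_\ell|\ge|E|$. If $\ell>R(\ell)$, the only maximizer is $z=0$. If $\ell<R(\ell)$, the only maximizer is given by $W=\ell(E-Y_\ell)/|E-Y_\ell|$, except possibly when $\ell=|E|$ or $Y_\ell=E$. Since $|A|<1$, this excludes at most two values of $\ell$ with $\ell<R(\ell)$.

The function $R$ is convex in the variable $\ell^{1-p/2}$. At the value $0$ of this variable it equals $\frac12|E-AE|+\frac12|E+AE|\le\sqrt2|E|$. For $\ell_1<\ell_2$ and $\tau:=(\ell_1/\ell_2)^{p/2-1}$ we get
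\[
 R(\ell_2)\le\tau R(\ell_1)+(1-\tau)\sqrt2|E|\le\big(1+(\sqrt2-1)(1-\tau)\big)R(\ell_1)\le\Big(1+\log\frac{\ell_2}{\ell_1}\Big)R(\ell_1),
\]
because $(\sqrt2-1)(p/2-1)\le1$. So $R(\ell_1)\le\ell_1$ implies $R(\ell_2)<\ell_2$. As $R$ is bounded at infinity, the maximizers $z^g_\ell$ define a truncation of the form \eqref{eq:interval}.

Since the maximizers are unique for almost every $\ell$, the convex function $H$ is differentiable, with $\nabla H(g)=\int_0^\infty\ell^{p/2-2}z_\ell^g\dd\ell$. Choosing $W=-\ell g/|g|$ for $\ell<L$ and $z=0$ otherwise, with $L$ large, shows that $H(g)/|g|\to\infty$ as $|g|\to\infty$. Hence $H(g)-g\cdot\phi$ attains its minimum, and there $\nabla H(g)=\phi$. For this $g$,
\[
 \int_0^\infty\ell^{p-3}\big(Y\cdot z_\ell-|z_\ell|^2\big)\dd\ell\le H(g)-g\cdot\phi=\int_0^\infty\ell^{p-3}\big(Y\cdot z^g_\ell-|z^g_\ell|^2\big)\dd\ell .
\]
So we can replace $z_\ell$ by $z^g_\ell$. The claim is proved.

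\medskip\noindent\textbf{Step 2: Reduction to a rotation.} If $r=0$ there is nothing to prove. Since $\cJ$ is homogeneous of degree $p$ under $(E,W_\ell)\mapsto(tE,tW_{\ell/t})$, we may assume that $r=1\ge|E|$. It then suffices to prove $\cJ\le-c_0|E|^2$. Put $b:=(p-1)/p$ and $s:=\ell/b$. As $|W_\ell|=\ell$, both $|W_\ell|^2$ and $|W_\ell|^2/s$ have integral $1/p$ against $\ell^{p-3}\dd\ell$ on $(0,1)$. Thus
\[
 \cJ=\int_0^1\ell^{p-3}\Big(-AE\cdot E+(E+AE)\cdot W_\ell-\frac{|W_\ell|^2}s\Big)\dd\ell+\cQ .
\]
We bound this quadratic form in $(E,W)$ without further use of the constraint $|W_\ell|=\ell$.

The form is affine in $A$, and $A$ is a convex combination of orthogonal maps. So we may take $A$ orthogonal. The form then splits over invariant lines and planes. We may therefore assume that the space is $\IC$ and that $A$ is multiplication by a number $a$ with $|a|=1$. Let $c:=\operatorname{Re}a$, so that $\cG(\zeta)=(c-\theta)|\zeta|^2$. Write $W_\ell=\frac s2(1+a)E+\eta_\ell$. Then
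\[
 z_\ell=z_\ell^0-\eta_\ell,\qquad z^0_\ell:=\Big(1-\frac s2(1+a)\Big)E,
\]
and
\[
 \cJ=-\mu(c-\vartheta)|E|^2-\int_0^1\ell^{p-3}\frac{|\eta_\ell|^2}s\dd\ell+\cQ,\qquad\mu:=\frac S{2(p-2)(p-1)^2},
\]
where we have used
\begin{equation}\label{eq:J0}
 \int_0^1\ell^{p-3}\Big(-c+\frac{1+c}2s\Big)\dd\ell=-\mu(c-\vartheta).
\end{equation}

Put $\rho:=\gamma(c-\theta)$ and $\rho_0:=\gamma(c-\vartheta)$, so that $\rho<\rho_0\le1/(1+\vartheta)$. In both cases below we show that $\cJ\le\Theta(c,\rho)|E|^2$, where $\Theta$ is continuous, strictly increasing in its second variable up to $\rho_0$, and $\Theta(c,\rho_0)\le0$. Then $\Theta(c,\rho)<0$, and compactness of the range $-1\le c\le1$ provides $c_0$. We shall use
\begin{equation}\label{eq:max}
 \max_\eta\Big(x|\zeta-\eta|^2-\frac{|\eta|^2}y\Big)=\frac x{1-xy}|\zeta|^2,\qquad y>0,\ xy<1 .
\end{equation}

\medskip\noindent\textbf{Step 3: The case $p\le9/2$.} By the Cauchy--Schwarz inequality and direct integration,
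\[
 \int_0^1\ell^{p-3}\frac{|\eta_\ell|^2}s\dd\ell\ge b\Big|\int_0^1\ell^{p/2-2}\eta_\ell\dd\ell\Big|^2,\qquad
 \int_0^1\ell^{p/2-2}z_\ell^0\dd\ell=\frac{p-(p-2)a}{(p-1)(p-2)}E .
\]
The squared modulus of the last expression is $\frac{4\mu}{p-2}(1-\vartheta c)|E|^2$. Let $\nu:=\frac{p(p-2)}{4(p-1)}$. For $2<p\le9/2$ we have $S\le4(p-1)$, that is, $\nu\le\vartheta$. In particular $\nu\rho_0<1$, and \eqref{eq:max} gives the bound with
\[
 \Theta(c,\rho):=-\mu(c-\vartheta)+\mu\,\frac{\rho\,(1-\vartheta c)}{1-\nu\rho}.
\]
Since $c-\vartheta=(1-\vartheta^2)\rho_0$ and $1-\vartheta c=(1-\vartheta^2)(1-\vartheta\rho_0)$, we find
\[
 \Theta(c,\rho_0)=-\mu(1-\vartheta^2)\frac{(\vartheta-\nu)\rho_0^2}{1-\nu\rho_0}\le0 .
\]

\medskip\noindent\textbf{Step 4: The case $p>9/2$.} For $0<\ell\le1$ we have
\begin{equation}\label{eq:57}
 \rho_0s\le\frac1{b(1+\vartheta)}=\frac12\Big(1+\frac1{p-1}\Big)\Big(1+\frac1{(p-1)^2}\Big)\le\frac{477}{686}<\frac57 .
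\end{equation}
We apply \eqref{eq:max} for each $\ell$ and obtain the bound with
\[
 \Theta(c,\rho):=-\mu(c-\vartheta)+\int_0^1\ell^{p-3}\frac\rho{1-\rho s}\Big(1-(1+c)s+\frac{1+c}2s^2\Big)\dd\ell .
\]
The last bracket is $|1-\frac s2(1+a)|^2$. Let $P(s):=\vartheta^2-\frac12(1+\vartheta)^2s+\frac12(1+\vartheta)s^2$. Multiplying out and using $c=\vartheta+(1-\vartheta^2)\rho_0$, we find
\[
 -c+\frac{1+c}2s+\frac{\rho_0}{1-\rho_0s}\Big(1-(1+c)s+\frac{1+c}2s^2\Big)=-\vartheta+\frac{1+\vartheta}2s+\frac{\rho_0P(s)}{1-\rho_0s}.
\]
Moreover,
\[
 \ell^{p-3}P(s)=\frac\vartheta{p-2}\,\frac{\mathrm d}{\mathrm d\ell}\Big(\ell^{p-2}(1-\ell)(\vartheta-\ell)\Big).
\]
By \eqref{eq:J0}, used for both $c$ and $\vartheta$, and an integration by parts,
\[
 \Theta(c,\rho_0)=\int_0^1\ell^{p-3}\frac{\rho_0P(s)}{1-\rho_0s}\dd\ell
 =-\frac{\vartheta\rho_0^2}{b(p-2)}\int_0^1\omega(\ell)\,\ell^{p+3}(1-\ell)(\vartheta-\ell)\dd\ell,
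\]
where $\omega(\ell):=\ell^{-5}(1-\rho_0s)^{-2}$. By \eqref{eq:57}, $\omega$ is decreasing. So the last integral is at least
\[
 \omega(\vartheta)\int_0^1\ell^{p+3}(1-\ell)(\vartheta-\ell)\dd\ell=\frac{2\,\omega(\vartheta)}{(p+4)(p+5)}\Big(\frac1{p+6}-\frac1S\Big).
\]
This is non-negative because $S\ge p+6$ for $p\ge4$. Hence $\Theta(c,\rho_0)\le0$, and the proof is complete.\qed

\section{Optimality of the exponents}\label{sec:examples}

We keep the normalization $\Lambda=1$. As is customary for such examples, we choose the solution and its flux first and the coefficients afterwards.

\begin{lem}\label{lem:coeff}
Let $u$ be $\R^m$-valued with $u$ and $E:=\nabla u$ locally square-integrable. Suppose that $\partial_tu=\dv\sigma$, where $|\sigma|\le|E|$ and $\sigma\cdot E\ge\theta|E|^2$ almost everywhere. Then $u$ solves \eqref{eq:sys} for real coefficients with $|A|\le1$ and $A\zeta\cdot\zeta\ge\theta|\zeta|^2$.
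\end{lem}

\begin{proof}
Put $A:=I$ where $E=0$, and elsewhere
\[
 A\zeta:=|E|^{-2}\big((\sigma\cdot E)\zeta+(E\cdot\zeta)\sigma-(\sigma\cdot\zeta)E\big).
\]
Then $AE=\sigma$ and $A\zeta\cdot\zeta=|E|^{-2}(\sigma\cdot E)|\zeta|^2$. On the span of $E$ and $\sigma$, the map $A$ is $|\sigma|/|E|$ times a rotation. On the orthogonal complement it is multiplication by $|E|^{-2}\sigma\cdot E\le 1$.
\end{proof}

\begin{rem}
By the same lemma, Theorems~\ref{thm:main} and~\ref{thm:grad} hold for nonlinear systems $\partial_tu=\dv\mathbf a(t,x,u,\nabla u)$ with $|\mathbf a(t,x,u,\zeta)|\le\Lambda|\zeta|$ and $\mathbf a(t,x,u,\zeta)\cdot\zeta\ge\lambda|\zeta|^2$.
\end{rem}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(i)}]
It suffices to treat $n=1$, since we can add variables on which $u$ does not depend. Choose $\theta'\in(\theta,1)$ with $\beta:=2\theta'/(1+\theta')<2\alpha$, and put $c:=2/\beta$. Define
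\[
 a(y):=(1+cy)e^{-y}\quad(y\ge0),\qquad a(y):=e^y\quad(y<0).
\]
For $y>0$ we have $a+a'=ce^{-y}$ and $a-a'=c(2y-1+\beta)e^{-y}$. Under the probability density proportional to $y^{-\beta}e^{-2y}$, the variable $2y$ has mean and variance $1-\beta$. Hence $a+a'$ and $a-a'$ are orthogonal in $\Lp^2((0,\infty),y^{-\beta}\dd y)$, and $\|a-a'\|^2=(1-\beta)\|a+a'\|^2$ in that space. As $\beta/(2-\beta)=\theta'$, this means
\begin{equation}\label{eq:profile}
 \int_0^\infty(a')^2\,y^{-\beta}\dd y=\int_0^\infty a^2\,y^{-\beta}\dd y,\qquad
 \int_0^\infty aa'\,y^{-\beta}\dd y=\theta'\int_0^\infty a^2\,y^{-\beta}\dd y .
\end{equation}

Let $0<h\le1$, let $N$ be a positive integer and identify $\R^{2N}$ with $\IC^N$. For $j\in\mathbb Z$ put $\xi_j:=e^{jh/2}$, and let $e_j(x)$ be $e^{\ii\xi_jx}$ times the standard basis vector with index $j$ modulo $N$. Define
\[
 u(t,x):=\sum_{j\in\mathbb Z}\xi_j^{-\beta}\big(a(-\xi_j^2t)e_j(x)-e_j(0)\big).
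\]
Since $0<\beta<1$ and $a$ is bounded and Lipschitz with $a(0)=1$, the series converges locally uniformly on $\R^2$. For $t\ne0$ we may differentiate term by term and find $\partial_tu=\partial_x\sigma$, where
\[
 E:=\partial_xu=\ii\sum_j\xi_j^{1-\beta}a(-\xi_j^2t)e_j,\qquad\sigma:=\ii\sum_j\xi_j^{1-\beta}a'(-\xi_j^2t)e_j .
\]
Both are bounded by $C|t|^{(\beta-1)/2}$ and are therefore locally square-integrable. As $u$ is continuous, the equation holds across $t=0$. For $t>0$ we have $\sigma=E$.

To treat $t<0$, let $g_1,g_2$ be real continuous functions with $|g_i(\tau)|\le Ce^{-\eps|\tau|}$. As $h\to0$ and $Nh\to\infty$, we have, uniformly in $\tau$ and $x$,
\begin{equation}\label{eq:riemann}
 h\Big(\sum_jg_1(\tau+jh)e_j(x)\Big)\cdot\Big(\sum_{j'}g_2(\tau+j'h)e_{j'}(x)\Big)\longrightarrow\int_\R g_1g_2 .
\end{equation}
Indeed, the diagonal terms form a Riemann sum. The other terms vanish unless $N$ divides $j-j'$, and their total is at most $Ch\sum_je^{-\eps|\tau+jh|/2}\sum_{l\ne0}e^{-\eps|l|Nh/2}$, which tends to $0$.

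We use \eqref{eq:riemann} with $\tau=\log|t|$ and the functions $e^{(1-\beta)\tau/2}a(e^\tau)$ and $e^{(1-\beta)\tau/2}a'(e^\tau)$. By \eqref{eq:profile}, $|\sigma|/|E|\to1$ and $\sigma\cdot E/|E|^2\to\theta'$, uniformly for $t<0$ and $x\in\R$. With the function $e^{-\beta\tau/2}(a(e^\tau)-1)$ we obtain, again uniformly,
\[
 h|t|^{-\beta}|u(t,x)-u(0,x)|^2\longrightarrow\int_0^\infty(a-1)^2y^{-1-\beta}\dd y>0 .
\]
Fix $\eta\in(\theta/\theta',1)$, and then fix $h$ small and $Nh$ large. Lemma~\ref{lem:coeff} applies to $u(\eta t,x)$ with flux $\eta\sigma(\eta t,x)$. Moreover, $|u(t,x)-u(0,x)|\ge C^{-1}|t|^{\beta/2}$ for all $t<0$ and all $x$. Since $\beta/2<\alpha$, this proves (i).
\end{proof}

The remaining examples are time-independent. They are variants of those of De Giorgi \cite{DG} and Meyers \cite{Meyers}, see also \cite[Sec.~2.5]{Koshelev}.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}\textup{(ii)} and \textup{(iii)}]
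Let $n\ge2$, $l\ge1$ and $N:=\sqrt{l(l+n-2)}$. Let $Y$ be the vector formed by an orthonormal basis of the real spherical harmonics of degree $l$, extended homogeneously of degree $0$. By the addition theorem $|Y|$ is constant, and we normalize $|Y|=1$. Then $\Delta Y=-N^2|x|^{-2}Y$ and $|\nabla Y|=N/|x|$. The matrices
\[
 e_1:=Y\otimes\frac x{|x|},\qquad e_2:=\frac{|x|}N\nabla Y
\]
are orthonormal. For $\mu<(n-2)/2$ put $u:=|x|^{-\mu}Y$ and
\[
 E:=\nabla u=|x|^{-\mu-1}(-\mu e_1+Ne_2),\qquad\sigma:=C_0|x|^{-\mu-1}\big(Ne_1+(n-2-\mu)e_2\big),
\]
with $C_0>0$ chosen so that $|\sigma|=|E|$. Both are locally square-integrable. Away from the origin,
\[
 \dv(|x|^{-\mu-1}e_1)=(n-2-\mu)|x|^{-\mu-2}Y,\qquad\dv(|x|^{-\mu-1}e_2)=-N|x|^{-\mu-2}Y,
\]
so $\dv\sigma=0$. This extends across the origin because $\mu<n-2$. Lemma~\ref{lem:coeff} applies whenever
\begin{equation}\label{eq:cos}
 \frac{\sigma\cdot E}{|E|^2}=\frac{N(n-2-2\mu)}{\sqrt{(\mu^2+N^2)(N^2+(n-2-\mu)^2)}}\ge\theta .
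\end{equation}

For (ii) take $\mu=n/p$, so that $u\notin\Lp^p_\loc$, and choose $l=l(n)$ such that $N/n\to\sqrt{p-1}/p$ as $n\to\infty$. The quotient in \eqref{eq:cos} tends to $1-2/p$, which exceeds $\theta$ if $p>p_0$.

For (iii) take $n=2$, $l=1$ and $\mu=2/q_0-1$, so that $m=2$. The quotient in \eqref{eq:cos} equals $q_0(q_0-2)/((q_0-1)^2+1)=\theta$, and $|\nabla u|$ is a multiple of $|x|^{-2/q_0}$. For larger $n$ and $m$ we add variables on which $u$ does not depend and components that vanish.
\end{proof}

\end{document}
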